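\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Remas}{Remarks}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Long time existence for the planar quantum Euler system with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional compressible Euler system with quantum pressure, for flows which are not irrotational. The first part of the paper concerns smooth solutions. We prove that they can only break down by reaching vacuum, and that a perturbation of size $\varepsilon$ of the state of rest lives for a time at least $\exp(c\,\varepsilon^{-2})$. The second part concerns large data of finite energy and bounded specific vorticity, with vacuum allowed. For these we construct global weak solutions which conserve the energy. Both results come from one bound on the high frequencies of the acoustic part. It grows polynomially in time and involves no derivative of the vorticity.
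\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider an inviscid compressible fluid which fills the plane and is subject to the quantum pressure of Bohm. Its density $\rho$ and its velocity $u$ tend to $1$ and $0$ at infinity and solve
\begin{equation}\label{QE}
\left\{
\begin{array}{l}
\partial_t\rho+\dive(\rho u)=0,\\[0.5ex]
\partial_tu+u\cdot\nabla u+\nabla g(\rho)=\nabla\Big(\dfrac{\Delta\sqrt\rho}{2\sqrt\rho}\Big),\\[1ex]
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}
\right.
\end{equation}
This is the Euler--Korteweg system with capillarity $1/(4\rho)$, also known as quantum hydrodynamics. We assume that $g\in C^\infty([0,\infty))$, $g(1)=0$, $\inf g'>0$, and that all the derivatives of $g$ grow at most polynomially. The model case is $g(\rho)=\rho-1$. The pressure is defined by $p'=\rho g'$, and smooth solutions conserve the energy
$$
\EE=\int_{\RR^2}\Big(\frac12\rho|u|^2+\frac12|\nabla\sqrt\rho|^2+G(\rho)\Big)dx,\qquad G(\rho)=\int_1^\rho g(\tau)\,d\tau .
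$$
We write $\omega=\curl u$ for the vorticity. When $\omega=0$, the Madelung transform turns \eqref{QE} into a nonlinear Schr\"odinger equation, and most of the long time theory relies on this fact. Our purpose is to do without this assumption.

The local theory is due to Benzoni-Gavage, Danchin and Descombes \cite{BDD}. We shall use it in the following form.

\begin{thmA}
Let $s>2$, $(\rho_0-1,u_0)\in H^{s+1}\times H^s$ and $\inf\rho_0>0$. Then \eqref{QE} has a unique maximal solution with $\rho>0$ and $(\rho-1,u)\in C([0,T^*);H^{s+1}\times H^s)$. Suppose that $T^*<\infty$, that $\rho$ takes its values in a compact subset of $(0,\infty)$, and that it stays bounded in $C^\alpha$ for some $\alpha\in(0,1)$. Then
$\int_0^{T^*}(\|\nabla^2\rho\|_{L^\infty}+\|\nabla u\|_{L^\infty})\,dt=\infty$.
\end{thmA}

For data of size $\varepsilon$ the energy method gives $T^*\ge c/\varepsilon$. For irrotational flows, dispersion yields larger powers of $1/\varepsilon$ in the plane \cite{BDS}, and small solutions are global in dimension at least three \cite{AH}. With vorticity, Audiard \cite{Aud} obtained in higher dimensions a lifespan of the order of the inverse of the size of the rotational part. Lower bounds in terms of the Mach and Weber numbers were given recently in \cite{KTY}.

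There is no vortex stretching in the plane, so one hopes to go far beyond the time $1/\varepsilon$. The obstacle is that the classical estimates of the acoustic part involve derivatives of $\omega$, for which only double exponential bounds are available. For the system without capillarity, they lead to a lifespan $\varepsilon^{-1}\log\log(1/\varepsilon)$, see \cite{DH,H}. Our first result overcomes this obstacle for \eqref{QE}.

\begin{thm}\label{thm1}
Let $(\rho_0,u_0)$ be as in Theorem A, with energy $\EE_0>0$, and assume that $\jx^2\omega_0\in L^1$.
\begin{enumerate}
\item If $T^*<\infty$, then $\inf_{[0,T^*)\times\RR^2}\rho=0$.
\item We have
$$1+T^*\ge c_1\exp(c_0/\EE_0).$$
The constant $c_0>0$ depends only on $g$. The constant $c_1>0$ depends only on $g$ and on an upper bound for
$$
\|\rho_0-1\|_{H^2}+\|1/\rho_0\|_{L^\infty}+\|u_0\|_{H^1}+\|\omega_0\|_{L^\infty}+\|\jx^2\omega_0\|_{L^1}.
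$$
\end{enumerate}
In particular, if $(\rho_0,u_0)=(1+\varepsilon\rho_1,\varepsilon u_1)$ with fixed $\rho_1,u_1$, then $T^*\ge\exp(c\,\varepsilon^{-2})$ for small $\varepsilon$.
\end{thm}

\begin{Remas}
\begin{enumerate}
\item The first assertion requires no smallness. Vacuum does form for some smooth data \cite{Aud}.
\item To our knowledge, no bound better than a power of $1/\varepsilon$ had been proved in the plane, even when $\omega_0=0$. We do not know whether small solutions are global.
\item The last assertion holds for every $g$ which is smooth near $1$ with $g'(1)>0$, and so for all polytropic laws. Indeed, after decreasing $c$, the proof keeps $\rho$ in any given neighborhood of $1$, and $g$ can be modified outside it.
\end{enumerate}
\end{Remas}

The strategy comes from Hmidi's work \cite{H} on the low Mach number limit of axisymmetric flows. There a transported quantity bounds the vorticity, Strichartz estimates bound the compressible part, and the two are combined in a criterion of Beale--Kato--Majda type. Here the transported quantity is the specific vorticity $q=\omega/\rho$. To reach the dispersion we write
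$$
u=\nabla\theta+A,\qquad \dive A=0,\qquad \psi=\sqrt\rho\,e^{i\theta}.
$$
Then $\psi$ solves a Schr\"odinger equation with vector potential $A$ and magnetic field $q|\psi|^2$. The main step is the following estimate for the dyadic blocks of $\psi$:
\begin{equation}\label{key0}
\|\Delta_k\nabla\psi(t)\|_{L^2}^2\le\|\Delta_k\nabla\psi(0)\|_{L^2}^2+C(1+t)^M2^{-k/6}.
\end{equation}
The constant $C$ depends only on the energy, on $\|q_0\|_{L^\infty}$ and on $\|\jx^2\omega_0\|_{L^1}$. The gain $2^{-k/6}$ reflects the fact that a wave of high frequency crosses the vortex region quickly, however rough the vorticity has become. By \eqref{key0}, a H\"older norm of $\rho$ grows at most polynomially. Since $\sqrt\rho-1$ is small in $H^1$, vacuum is then excluded for an exponentially long time.

The second part of the paper deals with large data of finite energy. As in \cite{AM1,AM2}, a \emph{weak solution} is a pair $(\sqrt\rho,\Lambda)$ of finite energy, where $\Lambda$ stands for $\sqrt\rho\,u$, such that $J=\sqrt\rho\,\Lambda$ satisfies in the sense of distributions
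\begin{equation}\label{weak}
\left\{
\begin{array}{l}
\partial_t\rho+\dive J=0,\\[0.3ex]
\partial_tJ+\dive\big(\Lambda\otimes\Lambda+\nabla\sqrt\rho\otimes\nabla\sqrt\rho\big)+\nabla p(\rho)=\frac14\nabla\Delta\rho .
\end{array}
\right.
\end{equation}
Antonelli and Marcati \cite{AM1,AM2} constructed global weak solutions for data generated by a wave function; see \cite{AHM} for a nonzero density at infinity. These solutions satisfy $\curl J=2\nabla\sqrt\rho\wedge\Lambda$, so they are irrotational away from vacuum. For rotational data there are dissipative solutions \cite{BGL}, which are not known to satisfy \eqref{weak}. There are also weak solutions obtained by convex integration \cite{DFM}, which satisfy the energy inequality for particular data. As far as we know, the existence of global weak solutions with nonincreasing energy was open for general rotational data.

We call a pair $(\psi_0,A_0)$ \emph{admissible} if
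$$
\nabla\psi_0\in L^2,\quad G(|\psi_0|^2)\in L^1,\quad A_0\in L^2,\quad\dive A_0=0,
$$
and if $\omega_0=\curl A_0$ satisfies $\jx^2\omega_0\in L^1$ and $\omega_0=q_0|\psi_0|^2$ with $q_0\in L^\infty$. The corresponding hydrodynamic data are $\sqrt{\rho_0}=|\psi_0|$ and $\Lambda_0=\im\big(\overline{\psi_0}(\nabla+iA_0)\psi_0\big)/|\psi_0|$, with $\Lambda_0=0$ where $\psi_0=0$. Every $(\rho_0,u_0)$ of finite energy with $\inf\rho_0>0$, $\omega_0\in L^\infty$ and $\jx^2\omega_0\in L^1$ is of this form. The class also contains data with vacuum and quantized vortices.

\begin{thm}\label{thm2}
For every admissible pair, the system \eqref{weak} has a global solution with data $(\sqrt{\rho_0},\Lambda_0)$ such that
$$
\sqrt\rho-1\in C(\RR_+;H^1),\qquad\Lambda\in C(\RR_+;L^2),\qquad\EE(t)=\EE(0)\quad\text{for all }t\ge0 .
$$
Moreover, there is a function $q$ with $\|q\|_{L^\infty}\le\|q_0\|_{L^\infty}$ such that
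\begin{equation}\label{pv}
\curl J=2\nabla\sqrt\rho\wedge\Lambda+q\rho^2,\qquad\partial_t(q\rho)+\dive(qJ)=0 .
\end{equation}
\end{thm}

This is an analogue of the existence part of Yudovich's theorem. We do not prove uniqueness, and our method is specific to the quantum capillarity.

To pass to the limit in \eqref{weak} one needs strong convergence at the exact regularity of the data. Here we use a second idea of \cite{H}: each datum belongs to a slightly smaller space, defined by a weight which depends on its profile. The estimate \eqref{key0} propagates this additional regularity uniformly along an approximating sequence.

Several other ingredients are borrowed. The description of rotational Madelung flows by a vector potential appears in the physics literature, see \cite{FT}; a constant $q$ corresponds to a Chern--Simons--Schr\"odinger system \cite{JP}. The local smoothing effect is classical \cite{CS}, and we deduce Strichartz estimates from it as in \cite{ST}. We also use normal forms \cite{Sh}, the principle that a gain of derivatives gives polynomial growth \cite{Bo}, and the argument of Brezis and Gallou\"et \cite{BG}.

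Section 2 collects the functional tools. In Section 3 we introduce the wave function and prove the bounds which follow from the energy and from the transport of $q$. Section 4 contains the linear dispersive estimates, and Section 5 the proof of \eqref{key0}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 6 and 7.

\section{Functional tools}

We write $\|\cdot\|_r$ for the norm of $L^r(\RR^2)$ and $L^m_TX$ for $L^m(0,T;X)$. We set $f^\perp=(-f_2,f_1)$, and $P$ denotes the Leray projector. The operator $\Delta^{-1}\dive$ is the convolution with $x/(2\pi|x|^2)$.

\subsection{Littlewood--Paley theory}
Let $(\Delta_k)_{k\ge0}$ be an inhomogeneous dyadic decomposition with real even kernels. For $k\ge1$, the spectrum of $\Delta_kf$ lies in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. We put $S_k=\sum_{j\le k}\Delta_j$. Whenever an integer $k\ge10$ is fixed, we write
$$
\lambda=2^k,\qquad f^\flat=S_{k-5}f,\qquad f^\sharp=f-f^\flat,\qquad\mathcal C_\lambda=\{\lambda/4\le|\xi|\le4\lambda\}.
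$$
For $\Phi\in\mathcal S$, let $\Phi_\lambda$ be the Fourier multiplier with symbol $\Phi(\xi/\lambda)$. We fix such a multiplier $\widetilde\Delta_k$, with $\Phi\in C_c^\infty(\RR^2\setminus\{0\})$ real and symbol equal to $1$ on $\mathcal C_\lambda$. Then
\begin{equation}\label{supp}
\Delta_k(hf^\flat)=\Delta_k\big((\widetilde\Delta_kh)f^\flat\big).
\end{equation}
We shall need the standard product and composition laws \cite[Chapter 2]{BCD}:
\begin{align}
\|hf\|_{H^\sigma}&\le C(\|h\|_\infty+\|\nabla h\|_2)\|f\|_{H^\sigma},\qquad|\sigma|<1,\label{prod}\\
\|\nabla(F(\psi))\|_{H^\sigma}&\le C(F,\|\psi\|_\infty)\|\nabla\psi\|_{H^\sigma},\qquad\sigma\ge0,\quad F\text{ smooth}.\label{comp}
\end{align}
If the derivatives of $F$ grow polynomially and $\sigma=2$, the last constant is polynomial in $\|\psi\|_\infty$.

\subsection{Weighted spaces}
We define
$$
\|f\|_Y=\|\jx^{1/5}f\|_{8/5},\qquad\|f\|_{Y'}=\|\jx^{-1/5}f\|_{8/3},\qquad\|f\|_Z=\|\jx^{1/5}f\|_8 .
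$$
Thus $Y'$ is the dual of $Y$, and $\|fh\|_Y\le\|f\|_Z\|h\|_2$.

\begin{lem}\label{tool}
Let $X$ be $Y$ or $Z$.
\begin{enumerate}
\item The operators $\Phi_\lambda$ are uniformly bounded on $X$, and
$$
\|\Phi_\lambda f\|_Z\le C\lambda\|f\|_Y,\quad\|\jx^{1/5}\Phi_\lambda f\|_2\le C\lambda^{1/4}\|f\|_Y,\quad\|f^\sharp\|_X+\|\widetilde\Delta_kf\|_X\le\frac C\lambda\|\nabla f\|_X .
$$
\item The Riesz transforms are bounded on $X$, and $\Delta^{-1}\dive$ maps $Y$ to $Z$.
\item If $\dive B=0$, then
$$
\|[\Phi_\lambda,B\cdot\nabla]f\|_2\le C\|\nabla B\|_\infty\|f\|_2,\qquad\|[\Phi_\lambda,B\cdot\nabla]f\|_Y\le C\|\nabla B\|_Z\|f\|_2 .
$$
\end{enumerate}
\end{lem}

\begin{proof}
The inequalities in (1) follow from Young's inequality and Taylor's formula, because $\jx\le2\langle x-y\rangle\langle y\rangle$. For (2), recall that singular integrals are bounded on $\{|x|^\alpha f\in L^r\}$ for $-2/r<\alpha<2/r'$ \cite{St}. Likewise the convolution with $|x|^{-1}$ maps $\{|x|^\alpha f\in L^{8/5}\}$ to $\{|x|^\alpha f\in L^8\}$ for $-1/4<\alpha<3/4$ \cite{SW}. We use $\alpha=0$ and $\alpha=1/5$. Finally, if $K$ is the kernel of $\Phi_\lambda$, the commutator in (3) is bounded pointwise by
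$$
\int_0^1\!\!\int|y|\,|\nabla K(y)|\,|\nabla B(x-\tau y)|\,|f(x-y)|\,dy\,d\tau ,
$$
and we conclude by Minkowski's inequality.
\end{proof}

\subsection{Heterogeneous spaces}
For a positive sequence $\Psi$ we set $\|f\|_\Psi^2=\sum_{k\ge0}\Psi(k)^2\|\Delta_kf\|_2^2$. The next statement is a case of \cite[Lemma 2]{H}.

\begin{lem}\label{psi}
For each $f\in L^2$ there is a nondecreasing sequence $\Psi$, tending to infinity, such that $\|f\|_\Psi<\infty$.
\end{lem}

\section{Energy estimates and dynamics of the vorticity}

\subsection{The wave function}
We treat together the system \eqref{QE} and its regularization. Let $\chi\ge0$ be smooth, even, supported in the unit ball and of integral one. Put $\chi_\delta=\delta^{-2}\chi(\cdot/\delta)$ for $0<\delta\le1$, and let $\chi_0$ be the Dirac mass. To a complex function $\psi$ and a real vector field $A$ we associate
$$
D=\nabla+iA,\qquad\rho=|\psi|^2,\qquad J=\im(\bar\psi D\psi),\qquad\varrho=\chi_\delta*\rho+\delta,\qquad\JJ=\chi_\delta*J .
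$$
Consider the system
\begin{equation}\label{S}\tag{$S_\delta$}
\left\{
\begin{array}{l}
i\partial_t\psi+\frac12D\cdot D\psi=(\Pi+g(\rho))\psi,\\[0.3ex]
\partial_tA-\nabla\Pi=-H^\perp,\qquad H=\chi_\delta*(q\JJ),\\[0.3ex]
\varrho\,\partial_tq+\JJ\cdot\nabla q=0,\\[0.3ex]
\dive A=0,\qquad\omega:=\curl A=\chi_\delta*(q\varrho),\qquad\Pi=\Delta^{-1}\dive H^\perp .
\end{array}
\right.
\end{equation}
A solution on $[0,T]$ is called \emph{regular} if the following conditions hold: $\psi$ and $q$ are bounded; $\nabla\psi$, $A$ and $\rho-1$ belong to $C([0,T];H^2)$; $\inf\varrho>0$; the field $\JJ/\varrho$ is bounded and Lipschitz in $x$; and $\jx^2q\varrho\in L^1$ at $t=0$.

The balance laws of the magnetic Schr\"odinger equation give
\begin{gather}
\partial_t\rho+\dive J=0,\label{mass}\\
\partial_tJ+\dive\re(D\psi\otimes\overline{D\psi})+\nabla p(\rho)-\tfrac14\nabla\Delta\rho=\omega J^\perp-\rho H^\perp .\label{mom}
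\end{gather}
The energy $\EE=\int\frac12|D\psi|^2+G(\rho)$ is conserved, since
$$
\frac{d\EE}{dt}=\int J\cdot(\partial_tA-\nabla\Pi)=-\int q\,\JJ\cdot\JJ^\perp=0 .
$$
We shall write the first equation of \eqref{S} as
\begin{equation}\label{NLS}
i\partial_t\psi+\tfrac12\Delta\psi+iA\cdot\nabla\psi=V\psi+F(\psi),\qquad V=\Pi+\tfrac12|A|^2,\quad F(\psi)=g(|\psi|^2)\psi .
\end{equation}

\begin{lem}\label{lift}
Under the assumptions of Theorem \ref{thm1}, the solution $(\rho,u)$ comes from a solution of $(S_0)$ which is regular on $[0,T]$ for all $T<T^*$, with $A=Pu$, $J=\rho u$, $H=\omega u$ and the same energy.
\end{lem}

\begin{proof}
The second equation of \eqref{QE} reads
$$
\partial_tu+\omega u^\perp+\nabla\mathcal B=0,\qquad\mathcal B=\frac12|u|^2+g(\rho)-\frac{\Delta\sqrt\rho}{2\sqrt\rho}.
$$
Hence $\partial_t\omega+\dive(\omega u)=0$, and $q=\omega/\rho$ is transported by $u$. With $A=Pu$ we get $\partial_tA=-PH^\perp=\nabla\Pi-H^\perp$. Choose $\theta_0$ with $\nabla\theta_0=u_0-Pu_0$, and put $\theta=\theta_0-\int_0^t(\Pi+\mathcal B)$. Then $u=\nabla\theta+A$. For $\psi=\sqrt\rho\,e^{i\theta}$, the first equation of $(S_0)$ is equivalent to the continuity equation together with $\partial_t\theta+\Pi+\mathcal B=0$.
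\end{proof}

\subsection{Some a priori estimates}
Until the end of Section 5 we fix $\delta\in[0,1]$, a regular solution of \eqref{S} on $[0,T]$, and a number $\mathcal M$ such that
$$
\EE+\|q(0)\|_\infty+\|\jx^2q(0)\varrho(0)\|_1\le\mathcal M .
$$
We write $a\lesssim b$ if $a\le C(1+T)^Mb$. Here $M$ depends only on $g$ and on the exponents which occur in the estimate, and $C$ may also depend on $\mathcal M$. Neither depends on $\delta$ or $k$. We write $a\lessapprox b$ if $a\lesssim\lambda^\eta b$ for every $\eta>0$, with $C$ and $M$ depending on $\eta$.

\begin{prop}\label{apriori}
We have $\|\sqrt\rho-1\|_{H^1}^2\le C(g)\EE$. Moreover, for $t\in[0,T]$, $\eta>0$, $1<r<\infty$ and $1<r_1<2<r_2<\infty$,
\begin{gather}
\|\nabla\psi\|_2+\|A\|_2+\|\jx^{1-\eta}A\|_\infty+\|\nabla A\|_r+\|\nabla V\|_{r_1}+\|V\|_{r_2}\lesssim1,\label{ap1}\\
\|\omega\|_Z+\|\nabla A\|_Z+\|V\|_Z+\|H\|_Y+\|\partial_tA\|_Y+\|\nabla V\|_Y\lesssim1 .\label{ap2}
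\end{gather}
\end{prop}

\begin{proof}
The first claim follows from $|\nabla|\psi||\le|D\psi|$ and $G(\rho)\ge c(\rho-1)^2$. In particular $\sqrt\rho-1$ and $\rho-1$ are bounded in $L^m$ for $2\le m<\infty$.

The norm $\|q\|_\infty$ is conserved, and \eqref{mass} gives $\partial_t(|q|\varrho)+\dive(|q|\JJ)=0$. So the measure $d\mu=|q|\varrho\,dx$ has constant mass. By the Cauchy--Schwarz inequality,
$$
|\JJ|\le\sqrt\varrho\,d,\qquad d=(\chi_\delta*|D\psi|^2)^{1/2},\qquad\|d\|_2^2\le2\EE .
$$
Therefore
$$
\frac d{dt}\int\jx^2d\mu\le2\|q\|_\infty^{1/2}\|d\|_2\Big(\int\jx^2d\mu\Big)^{1/2},
$$
and $\int\jx^2d\mu\lesssim1$. We also have $\int\varrho^m d\mu\lesssim1$ for every $m\ge0$. Set $W=|q|\sqrt\varrho$. Since $(|q|\varrho)^r\le C\varrho^{r-1}|q|\varrho$ for $r\ge1$ and $W^r\le C\varrho^{r/2-1}|q|\varrho$ for $r\ge2$, H\"older's inequality with respect to $\mu$ gives, whenever $0\le\alpha r<2$,
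\begin{equation}\label{wt}
\|\jx^\alpha\omega\|_r\lesssim1\quad(1\le r<\infty),\qquad\|\jx^\alpha W\|_r\lesssim1\quad(2\le r<\infty).
\end{equation}
As $|H|\le\chi_\delta*(Wd)$, the field $H$ is bounded in $Y$ and in $L^{r_1}$.

Next we estimate $A$ by the Biot--Savart law. The region $|x-y|\ge\jx/2$ contributes at most $C\|\omega\|_1/\jx$ to $|A(x)|$. For $r>2$ its complement contributes at most $C\jx^{1-2/r-\alpha}\|\jx^\alpha\omega\|_r$. Taking $r$ close to $2$ and $\alpha$ close to $2/r$, we find $|A|\lesssim\jx^{-1+\eta}$. Since $A\in L^2$ and $\omega\in L^1$, the mean of $\omega$ is zero. Hence $\|A\|_2\le C(\|\jx\omega\|_1+\|\omega\|_2)\lesssim1$, and
$$\|\nabla\psi\|_2\le\|D\psi\|_2+\|A\|_2+\|A\|_\infty\|\sqrt\rho-1\|_2\lesssim1.$$
The remaining bounds follow from \eqref{wt}, Lemma \ref{tool}(2) and its unweighted versions. We use here $\partial_tA=-PH^\perp$ and $\|\nabla|A|^2\|_Y\le C\|A\|_2\|\nabla A\|_Z$.
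\end{proof}

\section{Strichartz estimates}

Fix $k\ge10$ and consider the operator
$$
L_k=i\partial_t+\tfrac12\Delta+iA^\flat\cdot\nabla .
$$
The field $A^\flat$ is real, smooth and divergence free, so $L_k$ has a unitary propagator $\mathcal U(t,s)$ on $L^2$. By \eqref{ap1} and Bernstein's inequality,
\begin{equation}\label{Aflat}
|A^\flat|\lesssim\jx^{-1+\eta},\qquad\|\nabla A^\flat\|_\infty+\lambda\|A^\sharp\|_\infty\lessapprox1 .
\end{equation}
In this section $(m,r)$ is any pair with $m>2$ and $1/m+1/r=1/2$. We use the Strichartz estimate $\|e^{it\Delta/2}f\|_{L^mL^r}\le C\|f\|_2$. We also use the Christ--Kiselev lemma \cite{CK}: if an integral operator in time is bounded from $L^2_t$ to $L^m_t$, with values in Banach spaces and $m>2$, then so is its restriction to $s<t$.

\begin{prop}\label{lin}
Let $L_kw=f_1+f_2$ on $[0,T]$, where $w$ and $f_2$ have spectrum in $\mathcal C_\lambda$. Then, for every $\eta>0$,
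\begin{gather}
\|w(t)\|_2\le\|w(0)\|_2+\int_0^t\|f_1\|_2\,ds+C(1+T)^M\lambda^{-1/5+\eta}\|f_2\|_{L^2_TY},\label{lin1}\\
\|w\|_{L^m_TL^r}\lessapprox\|w(0)\|_2+\|f_1\|_{L^1_TL^2}+\lambda^{-1/5}\|f_2\|_{L^2_TY}.\label{lin2}
\end{gather}
If $f_2=0$, then also
\begin{equation}\label{lin3}
\|w\|_{L^2_TY'}\lessapprox\lambda^{-1/5}\big(\|w(0)\|_2+\|f_1\|_{L^1_TL^2}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $L_k\phi=0$ with $\|\phi\|_2=1$, and let $\Phi\in C_c^\infty(\RR^2\setminus\{0\})$. Put $\zeta=\Phi_\lambda\phi$. By Lemma \ref{tool}(3) and \eqref{Aflat}, the function $h=L_k\zeta=-i[\Phi_\lambda,A^\flat\cdot\nabla]\phi$ satisfies $\|h\|_2\lessapprox1$.

{\bf(1)} \emph{Local smoothing.} Let $R\ge1$, $l\in\{1,2\}$, $n=\arctan(x_l/R)$ and $j=\im(\bar\zeta\nabla\zeta)$. Integrating by parts, we get
$$
\frac d{dt}\int n\,j_l=\int n'|\partial_l\zeta|^2-\frac14\int n'''|\zeta|^2+\int\big(n'A^\flat_lj_l-n\,\partial_lA^\flat\cdot j\big)+O(\lambda\|h\|_2).
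$$
We have $\|j\|_1\le C\lambda$, and $n'\ge1/(2R)$ on the ball $B_R$. Hence $\int_0^T\!\int_{B_R}|\partial_l\zeta|^2\lessapprox R\lambda$. We apply this to the symbols $-i\xi_l|\xi|^{-2}\Phi(\xi)$ and sum over $l$. This yields
\begin{equation}\label{LS}
\|\Phi_\lambda\phi\|_{L^2_TL^2(B_R)}\lessapprox(R/\lambda)^{1/2},\qquad R\ge1 .
\end{equation}
The same bound holds for the free evolution.

{\bf(2)} \emph{Strichartz estimate.} Choose $\Phi'\in C_c^\infty(\RR^2\setminus\{0\})$ real and equal to $1$ on the support of $\Phi$. Then
$$
\zeta(t)=e^{it\Delta/2}\zeta(0)-i\int_0^te^{i(t-s)\Delta/2}\,\Phi'_\lambda\big(h-iA^\flat\cdot\nabla\zeta\big)\,ds .
$$
By \eqref{Aflat}, the restriction of $A^\flat\cdot\nabla\zeta$ to $|x|>\lambda$ is $\lessapprox1$ in $L^2$. Like $h$, it is handled by the free Strichartz estimate. We split the rest into $k+1$ pieces $h_R$, supported in $B_1$ or in $B_R\setminus B_{R/2}$, with $R\le\lambda$ dyadic. From \eqref{Aflat} and \eqref{LS},
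$$
\|h_R\|_{L^2_TL^2}\lessapprox R^{-1}\lambda\,(R/\lambda)^{1/2}=(\lambda/R)^{1/2}.
$$
The dual of \eqref{LS} for the free evolution gives $\|\int_0^Te^{-is\Delta/2}\Phi'_\lambda h_R\,ds\|_2\lessapprox(R/\lambda)^{1/2}\|h_R\|_{L^2_TL^2}$. We combine this with the free Strichartz estimate and the Christ--Kiselev lemma, and we sum over $R$. We obtain
\begin{equation}\label{Str}
\|\Phi_\lambda\phi\|_{L^m_TL^r}\lessapprox1 .
\end{equation}

{\bf(3)} \emph{Conclusion.} Using \eqref{LS} for dyadic $R\le\lambda$, and the $L^2$ bound for $|x|>\lambda$, we find $\|\jx^{-1/2}\zeta\|_{L^2_TL^2}\lessapprox\lambda^{-1/2}$. By H\"older's inequality and \eqref{Str},
\begin{equation}\label{gain}
\|\Phi_\lambda\phi\|_{L^2_TY'}\le\|\jx^{-1/2}\zeta\|_{L^2_TL^2}^{2/5}\,\|\zeta\|_{L^2_TL^{24/7}}^{3/5}\lessapprox\lambda^{-1/5}.
\end{equation}
Now write Duhamel's formula for $w$ with the propagator $\mathcal U$, and note that $w=\widetilde\Delta_kw$ and $f_2=\widetilde\Delta_kf_2$. The contributions of $w(0)$ and $f_1$ are estimated by unitarity, \eqref{Str}, \eqref{gain} and Minkowski's inequality. The dual of \eqref{gain} reads
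$$
\Big\|\int_0^t\mathcal U(0,s)\widetilde\Delta_kf_2(s)\,ds\Big\|_2\lessapprox\lambda^{-1/5}\|f_2\|_{L^2_TY}.
$$
This gives \eqref{lin1}. Together with \eqref{Str} and the Christ--Kiselev lemma, it also gives \eqref{lin2}.
\end{proof}

\section{Control of the high frequencies}

\begin{prop}\label{key}
For every $m<\infty$ we have
\begin{equation}\label{Linf}
\|\psi\|_{L^m_TL^\infty}+\|\psi\|_{L^3_TC^{1/2}}\lesssim1 .
\end{equation}
Moreover, for all $k\ge0$ and $t\in[0,T]$,
\begin{equation}\label{key1}
\|\Delta_k\nabla\psi(t)\|_2^2\le\|\Delta_k\nabla\psi(0)\|_2^2+C(1+T)^M2^{-k/6},
\end{equation}
where $M$ depends only on $g$, and $C$ only on $g$ and $\mathcal M$.
\end{prop}

\begin{proof}
The blocks with $k<10$ are controlled by Proposition \ref{apriori}, so let $k\ge10$. Put $v=\partial_l\psi$ and $w=\Delta_kv$. We have $\partial_l(F(\psi))=av+b\bar v$, where
$$
a=g(\rho)+\rho g'(\rho)\in\RR,\qquad b=g'(\rho)\psi^2 .
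$$
We differentiate \eqref{NLS} and localize it in frequency:
\begin{gather}
L_kw=f+\Delta_k(av+b\bar v),\label{eqw}\\
f=-i[\Delta_k,A^\flat\cdot\nabla]v-i\Delta_k\dive(A^\sharp v)+\Delta_k\big(-i\partial_lA\cdot\nabla\psi+\psi\,\partial_lV+Vv\big).\notag
\end{gather}

{\bf(1)} \emph{Proof of \eqref{Linf}.} The first two terms of $f$ are $\lessapprox1$ in $L^2$, by Lemma \ref{tool}(3) and \eqref{Aflat}. The functions $\psi$, $a$ and $b$ are bounded in $L^\infty+L^m$ for every large $m<\infty$. By \eqref{ap1}, each of the products $\partial_lA\cdot\nabla\psi$, $\psi\,\partial_lV$, $Vv$, $av$ and $b\bar v$ is therefore bounded in $L^r+L^2$ for every $r<2$ close to $2$. Bernstein's inequality then gives $\|L_kw\|_2\lessapprox1$. From Proposition \ref{lin} we deduce
\begin{equation}\label{wbound}
\|w\|_{L^m_TL^r}\lessapprox1,\qquad\|w\|_{L^2_TY'}\lessapprox\lambda^{-1/5},
\end{equation}
for $m>2$ and $1/m+1/r=1/2$. It follows that $\|\Delta_k\psi\|_{L^m_TL^\infty}\lessapprox\lambda^{-1+2/r}=\lambda^{-2/m}$, which implies \eqref{Linf}.

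{\bf(2)} \emph{The terms containing the vorticity.} By \eqref{eqw},
\begin{equation}\label{en}
\frac d{dt}\|w\|_2^2=2\im\int\big(f+\Delta_k(av+b\bar v)\big)\bar w\,dx .
\end{equation}
Lemma \ref{tool} and \eqref{ap2} give
$$
\|f\|_Y\le C\big(\|\nabla A\|_Z+\|V\|_Z\big)\|\nabla\psi\|_2+C\|\nabla V\|_Y\|\psi\|_\infty\lesssim1+\|\psi\|_\infty .
$$
In view of \eqref{Linf} and \eqref{wbound}, the contribution of $f$ to the time integral of \eqref{en} is $\lessapprox\lambda^{-1/5}$.

{\bf(3)} \emph{The pressure.} By \eqref{Linf}, we have $\|(a,b)\|_{L^1_TC^{1/2}}\lesssim1$. Also
$$\|\Delta_k(av)-aw\|_2\le C\lambda^{-1/2}\|a\|_{C^{1/2}}\|v\|_2,$$
and the same holds for $\Delta_k(b\bar v)-b\bar w$. Since $a$ is real, $\im\int a|w|^2=0$. It remains to estimate $\int_0^t\!\int\bar b\,w^2$.

Let $\beta$ be the function obtained from $\bar b$ by replacing $\psi$ with $S_{\lfloor k/2\rfloor}\psi$. From \eqref{Linf}, \eqref{NLS}, \eqref{ap1} and Bernstein's inequality,
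$$
\|\bar b-\beta\|_{L^1_TL^\infty}\lesssim\lambda^{-1/4},\qquad\|\beta\|_\infty\lessapprox1,\qquad\|\nabla\beta\|_\infty\lessapprox\lambda^{1/2},\qquad\|\partial_t\beta\|_\infty\lessapprox\lambda .
$$
By Step (1), $\partial_tw=\frac i2\Delta w+e$, where $\|e\|_2\lessapprox\lambda$ and $e$ has spectrum in $\mathcal C_\lambda$. Put $z=\Delta^{-1}w$. Two integrations by parts give
$$
\frac d{dt}\int\beta wz=i\int\beta w^2+\frac i2\int\nabla\beta\cdot(w\nabla z-z\nabla w)+\int\big(wz\,\partial_t\beta+\beta ez+\beta w\,\Delta^{-1}e\big).
$$
The last two integrals are $\lessapprox\lambda^{-1/2}$, and $|\int\beta wz|\lessapprox\lambda^{-2}$. Hence $|\int_0^t\!\int\beta w^2|\lessapprox\lambda^{-1/2}$.

Altogether, $\|w(t)\|_2^2-\|w(0)\|_2^2\lessapprox\lambda^{-1/5}$. We obtain \eqref{key1} by taking $\eta=1/30$ and summing over $l$.
\end{proof}

\section{Smooth solutions}

In this section we prove Theorem \ref{thm1}. Let $(\psi,A,q)$ be given by Lemma \ref{lift}. The norms listed in the theorem control $\mathcal M$ and $\|\nabla\psi(0)\|_{H^1}$. By \eqref{key1} and Bernstein's inequality,
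\begin{equation}\label{holder}
\|\psi(t)\|_{C^{1/12}}+\sup_{k\ge0}2^{k/12}\|\Delta_k\nabla\psi(t)\|_2\le C_2(1+t)^M,\qquad0\le t<T^*,
\end{equation}
where $C_2$ depends only on these norms and on $g$.

\subsection{Continuation up to vacuum}
Assume that $T^*<\infty$ and $\inf\rho>0$. We shall contradict Theorem A. In this subsection the constants may depend on the data, on $T^*$ and on $\inf\rho$. All estimates are made on $[0,T]$ and are uniform in $T<T^*$. By \eqref{holder}, the functions $\psi$, $1/\psi$ and $\omega=q\rho$ are bounded. We say that $(P_\sigma)$ holds if $\nabla\psi$ is bounded in $H^{\sigma-1}$ on $[0,T^*)$. This is true for $\sigma<13/12$, again by \eqref{holder}.

\begin{prop}\label{boot}
Let $1<\sigma<2$ and assume $(P_\sigma)$. Then $(P_{\sigma+1/6})$ holds, and
$$\|\Delta_k\psi\|_{L^2_TL^\infty}\lesssim2^{-k(\sigma+1/7)}.$$
\end{prop}

\begin{proof}
Let $k\ge10$. The difficulty is that $A$ and $V$ have only one derivative. We isolate the terms in which they carry the high frequency, and remove them by a normal form.

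{\bf(1)} \emph{Preliminary bounds.} We have $u=A+\im(\nabla\psi/\psi)$, which is bounded in $H^{\sigma-1}$ by \eqref{prod}. Consequently
\begin{equation}\label{b1}
\|\psi^\sharp\|_2+\lambda^{-1}\|u^\sharp\|_2\lesssim\lambda^{-\sigma},\qquad\|\nabla\psi^\flat\|_\infty+\|u^\flat\|_\infty+\lambda^{-1}\|\nabla u^\flat\|_\infty\lesssim\lambda^{2-\sigma}.
\end{equation}
The field $H=\omega u$ is bounded in $L^1\cap L^r$ for some $r>2$. So $V$ is bounded in $L^\infty$, and $\nabla V$ and $\partial_tA$ are bounded in $L^2$. From \eqref{NLS},
$$
\partial_tu=\partial_tA+\nabla\Big(\re\frac{\Delta\psi}{2\psi}-\im\frac{A\cdot\nabla\psi}\psi-V-g(\rho)\Big),
$$
and $\Delta\psi/\psi$ is bounded in $H^{\sigma-2}$ by \eqref{prod}. This identity and \eqref{NLS} give
\begin{equation}\label{b2}
\|\partial_tu^\flat\|_2+\|\nabla\partial_t\psi^\flat\|_2+\|\partial_t\psi^\flat\|_\infty\lesssim\lambda^{3-\sigma}.
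\end{equation}

{\bf(2)} \emph{Splitting of the equation.} Put $V_*=\Delta^{-1}\dive\big(\omega(u^\flat)^\perp\big)+\frac12|A|^2$. Then
$$
L_k\Delta_k\psi=\Delta_kF(\psi)+f+R,
$$
where
\begin{align*}
R&=\Delta_k\big(-iA\cdot\nabla\psi^\flat+V_*\psi^\flat\big),\\
f&=-i[\Delta_k,A^\flat\cdot\nabla]\psi^\sharp-i\Delta_k\dive(A^\sharp\psi^\sharp)+\Delta_k(V\psi^\sharp)+\Delta_k\big((V-V_*)\psi^\flat\big).
\end{align*}
Both have spectrum in $\mathcal C_\lambda$. By \eqref{supp}, we may apply $\widetilde\Delta_k$ to every factor of $\psi^\flat$ or $\nabla\psi^\flat$. Lemma \ref{tool}, \eqref{ap2} and \eqref{b1} give
$$
\|f\|_Y\lesssim\big(\|\nabla A\|_Z+\|V\|_Z\big)\|\psi^\sharp\|_2+\lambda^{-1}\|\omega\|_Z\|u^\sharp\|_2\lesssim\lambda^{-\sigma}.
$$
We claim that
\begin{equation}\label{R}
\|R\|_Y\lesssim\lambda^{-1},\qquad\|R\|_\infty\lesssim\lambda^{1-\sigma},\qquad\|\partial_tR\|_Y\lesssim\lambda^{2-\sigma}.
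\end{equation}
Indeed, \eqref{ap1}, \eqref{ap2}, \eqref{b1} and the boundedness of $\omega$ yield
$$
\|\widetilde\Delta_kA\|_Z+\|\widetilde\Delta_kA\|_\infty+\|\widetilde\Delta_kV_*\|_Y\lesssim\lambda^{-1},\qquad\|\widetilde\Delta_kV_*\|_\infty\lesssim\lambda^{1-\sigma}.
$$
This proves the first two bounds. With \eqref{b2}, it also controls the terms of $\partial_tR$ in which the derivative falls on $\psi^\flat$. Next, since $\partial_tA=-P(\omega u^\perp)$,
$$
\|\widetilde\Delta_k\partial_tA\|_Z\lesssim\|\omega\|_Z\|u^\flat\|_\infty+\lambda\|\omega u^\sharp\|_Y\lesssim\lambda^{2-\sigma}.
$$
Finally, the equation $\partial_t\omega=-\dive H$ gives, for each component of $u^\flat$,
$$
\partial_t(\omega u_l^\flat)=-\dive(Hu_l^\flat)+H\cdot\nabla u_l^\flat+\omega\,\partial_tu_l^\flat .
$$
Therefore
$$
\|\widetilde\Delta_k\partial_tV_*\|_Y\lesssim\|H\|_Y\big(\|u^\flat\|_\infty+\lambda^{-1}\|\nabla u^\flat\|_\infty\big)+\lambda^{-1}\|\omega\|_Z\|\partial_tu^\flat\|_2+\|A\|_\infty\|\partial_tA\|_Y\lesssim\lambda^{2-\sigma}.
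$$
We multiply these two bounds by $\|\nabla\psi^\flat\|_2$ and $\|\psi^\flat\|_\infty$ respectively, and \eqref{R} follows.

{\bf(3)} \emph{The normal form.} Let $z=2\Delta^{-1}R$ and $w=\Delta_k\psi-z$. By \eqref{R} and Lemma \ref{tool}(1), we have $\|z\|_2\lesssim\lambda^{-11/4}$ and $\|z\|_\infty\lesssim\lambda^{-1-\sigma}$. Moreover
$$
L_kw=\Delta_kF(\psi)+f_2,\qquad f_2=f-i\partial_tz-iA^\flat\cdot\nabla z,\qquad\|f_2\|_Y\lesssim\lambda^{-\sigma}+\lambda^{-2}\lesssim\lambda^{-\sigma}.
$$
The spectrum of $f_2$ lies in $\mathcal C_\lambda$. Hence \eqref{lin1} gives
$$
\|\Delta_k\psi(t)\|_2\le\|\Delta_k\psi(0)\|_2+\int_0^t\|\Delta_kF(\psi)\|_2\,ds+C\lambda^{-\sigma-1/5+\eta}.
$$
Choose $\eta<1/30$, multiply by $\lambda^{\sigma+1/6}$ and take the $\ell^2$ norm in $k$. The resulting norm is finite for $t<T^*$, since $\nabla\psi(t)\in H^2$. The composition law \eqref{comp} and Gronwall's lemma now give $(P_{\sigma+1/6})$.

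In particular $\|\Delta_kF(\psi)\|_2\lesssim\lambda^{-\sigma-1/6}$, so \eqref{lin2} yields $\|w\|_{L^m_TL^r}\lessapprox\lambda^{-\sigma-1/6}$. We take $r$ large and apply Bernstein's inequality. Together with the bound for $\|z\|_\infty$, this gives the second assertion.
\end{proof}

After finitely many applications of Proposition \ref{boot}, we know $(P_\sigma)$ for all $\sigma<2$. We apply it once more with $\sigma=2-1/14$, and we obtain
$$
\nabla\psi\in L^\infty(0,T^*;L^\infty),\qquad\nabla^2\psi\in L^2(0,T^*;L^\infty).
$$
Thus $\rho$ is uniformly Lipschitz, and $\nabla^2\rho$ and $\nabla(u-A)$ belong to $L^1(0,T^*;L^\infty)$. Let $U(t)=\int_0^t\|\nabla u\|_\infty$, and choose $\alpha\in(0,1)$ with $q_0\in C^\alpha$. Since $q$ is transported by $u$, we have $\|\omega(t)\|_{C^\alpha}\lesssim e^{U(t)}$. The logarithmic estimate for the Biot--Savart law gives
$$
\|\nabla A(t)\|_\infty\lesssim\log\big(e+\|\omega(t)\|_{C^\alpha}\big)\lesssim1+U(t).
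$$
By Gronwall's lemma, $U$ is bounded on $[0,T^*)$. This contradicts Theorem A and proves the first part of Theorem \ref{thm1}.

\subsection{Lower bound for the lifespan}
Put $\varsigma=\sqrt\rho-1=|\psi|-1$. Its H\"older seminorm is at most that of $\psi$. For each integer $N\ge0$, Proposition \ref{apriori} and \eqref{holder} give
$$
\|\varsigma(t)\|_\infty\le\|S_N\varsigma\|_\infty+\|\varsigma-S_N\varsigma\|_\infty\le C_1\sqrt{(N+1)\EE_0}+CC_2(1+t)^M2^{-N/12},
$$
where $C_1$ depends only on $g$. We may assume that $16C_1^2\EE_0\le1$, since otherwise the claim holds with a small $c_1$. Take $N+1=\lfloor(16C_1^2\EE_0)^{-1}\rfloor$, so that the first term is at most $1/4$.

If $T^*<\infty$, the first part of the theorem shows that $\|\varsigma\|_\infty$ exceeds $1/2$ before $T^*$. Therefore
$$
CC_2(1+T^*)^M2^{-N/12}\ge\tfrac14 .
$$
This is the second part, because $M$ and $C_1$ depend only on $g$. For the data $(1+\varepsilon\rho_1,\varepsilon u_1)$ we have $\EE_0\le C\varepsilon^2$, which gives the last assertion. \qed

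\section{Finite energy solutions}

We now prove Theorem \ref{thm2}. Let $(\psi_0,A_0)$ be admissible.

\subsection{Approximate solutions}
Fix $0<\delta\le1$, and let $\psi_{0,\delta}=\chi_{\delta'}*\psi_0$ with $\delta'\le\delta$. As $\delta'\to0$, the difference $\psi_{0,\delta}-\psi_0$ tends to zero in $H^1$, so $|\psi_{0,\delta}|^2-\rho_0$ tends to zero in $L^2$. We can thus choose $\delta'$ in such a way that
$$\varrho(0)=\chi_\delta*|\psi_{0,\delta}|^2+\delta\ge\chi_\delta*\rho_0.$$
We prescribe
$$
\psi(0)=\psi_{0,\delta},\qquad A(0)=\chi_\delta*\chi_\delta*A_0,\qquad q(0)=\frac{\chi_\delta*\omega_0}{\varrho(0)} .
$$
Then $|q(0)|\le\|q_0\|_\infty$, and the constraints on $\dive A$ and $\curl A$ hold at $t=0$. The energies of these data converge to that of $(\psi_0,A_0)$, and $\mathcal M$ can be taken independent of $\delta$.

We first solve the three evolution equations of \eqref{S} with $\Pi=0$, for the unknown
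$$(\psi-\psi_{0,\delta},A,q)\in H^3\times H^4\times H^3.$$
The first equation consists of the skew-adjoint operator $\frac i2\Delta$, a real transport term and terms of order zero. The fields $H$ and $\JJ/\varrho$ are smoothing and locally Lipschitz functions of the unknown. The usual energy method therefore gives a maximal solution.

The constraint on $\curl A$ persists, because both of its sides have time derivative $-\dive H$. Now put $\Pi=\Delta^{-1}\dive H^\perp$ and $\Theta=\int_0^t\Pi$, and replace $(\psi,A)$ by $(e^{-i\Theta}\psi,A+\nabla\Theta)$. This does not change $\rho$, $J$ or $H$, and it produces a regular solution of \eqref{S}.

This solution is global. Indeed, for fixed $\delta$ the conserved quantities bound $H$ in every $H^m$ and $\JJ/\varrho$ in every $W^{m,\infty}$. So $A$ and $q$ remain bounded in their spaces on bounded time intervals. Before the change of gauge, \eqref{comp} gives
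$$
\frac d{dt}\|\psi-\psi_{0,\delta}\|_{H^3}\le C_{\delta,T}(1+\|\psi\|_\infty)^M\big(1+\|\psi-\psi_{0,\delta}\|_{H^3}\big),\qquad t\le T.
$$
The coefficient is integrable in time by \eqref{Linf}, which rules out blow-up.

We denote the solution of \eqref{S} by $(\psi_\delta,A_\delta,q_\delta)$, and use the same index for the associated quantities.

\subsection{Compactness}
Fix $T>0$. Apply Lemma \ref{psi} to $\nabla\psi_0$, and replace $\Psi(k)$ by $\min(\Psi(k),2^{k/15})$. Since $\|\Delta_k\nabla\psi_{0,\delta}\|_2\le\|\Delta_k\nabla\psi_0\|_2$, the estimate \eqref{key1} gives
\begin{equation}\label{tail}
\sup_{\delta,\;t\le T}\|\nabla\psi_\delta(t)\|_\Psi<\infty,\qquad\text{hence}\qquad\tau_N:=\sup_{\delta,\;t\le T}\|(1-S_N)\nabla\psi_\delta(t)\|_2\xrightarrow[N\to\infty]{}0 .
\end{equation}
By \eqref{NLS} and Proposition \ref{apriori}, $\partial_t\psi_\delta$ is bounded in $L^\infty_TH^{-1}_{\rm loc}$. Also $A_\delta$ is bounded in $L^\infty_TW^{1,8}$, and $\partial_tA_\delta$ in $L^\infty_TY$. By Ascoli's theorem and a diagonal argument, there is a sequence $\delta\to0$ along which, for every $T$,
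$$
\psi_\delta\to\psi\ \text{ in }C([0,T];H^1_{\rm loc}),\qquad A_\delta\to A\ \text{ locally uniformly},\qquad q_\delta\rightharpoonup q\ \text{ weakly-$*$ in }L^\infty .
$$

We next show that no energy escapes to infinity. Let $\vartheta_R=\vartheta(\cdot/R)$, where $\vartheta$ is smooth, vanishes on $B_1$ and equals $1$ outside $B_2$. Put $v=\nabla\psi_\delta$. With the notation of Section 5,
$$
\big(i\partial_t+\tfrac12\Delta\big)S_Nv=S_N\nabla\big(-iA_\delta\cdot\nabla\psi_\delta+V_\delta\psi_\delta\big)+S_N(av+b\bar v).
$$
By Proposition \ref{apriori}, Lemma \ref{tool}(1) and \eqref{Linf}, the first term on the right is bounded by a constant $C_N$ in $L^1_TL^2$, even after multiplication by $\jx^{1/5}$. Moreover $\|[\vartheta_R,S_N]\|_{L^2\to L^2}\le C/R$ and $\|[\vartheta_R,\Delta]S_Nv\|_2\le C_N/R$. The $L^2$ estimate for $\vartheta_RS_Nv$ thus yields
$$
\|\vartheta_Rv(t)\|_2\le2\tau_N+\|\vartheta_Rv(0)\|_2+C_NR^{-1/5}+C\int_0^t\|(a,b)\|_\infty\|\vartheta_Rv\|_2\,ds .
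$$
The last constant $C$ does not depend on $N$. We apply Gronwall's lemma and \eqref{Linf}, and let $R\to\infty$ and then $N\to\infty$. This shows that $\sup_{\delta,t\le T}\|\vartheta_Rv\|_2\to0$. Hence $\nabla\psi_\delta\to\nabla\psi$ in $C([0,T];L^2)$.

The difference $A_\delta(t)-A_\delta(0)$ is bounded in $Y\cap L^\infty$, so it is uniformly small in $L^2$ outside large balls. It follows that $A_\delta\to A$ in $C([0,T];L^2\cap L^4)$. Since $|\psi_\delta|-1$ is bounded in $H^1$, we deduce that
\begin{equation}\label{conv}
D_\delta\psi_\delta\to D\psi\ \text{ in }C([0,T];L^2),\qquad J_\delta\to J\ \text{ in }C([0,T];L^2+L^{3/2}).
\end{equation}
By \eqref{mass}, the difference $\rho_\delta-\rho$ then tends to zero in $C([0,T];H^{-2})$. It is bounded in $H^{1/2}$ and in every $L^m$ with $2\le m<\infty$. So it tends to zero in $C([0,T];L^m)$ for these $m$, and $G(\rho_\delta)\to G(\rho)$ in $C([0,T];L^1)$. Therefore the limit conserves the energy.

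\subsection{Passage to the limit}
The mollified quantities $\varrho_\delta$ and $\JJ_\delta$ converge strongly to $\rho$ and $J$ in $L^{3/2}_{\rm loc}$ in space and time. Together with \eqref{ap2}, this gives
$$
\omega_\delta\rightharpoonup q\rho\ \text{ in }L^8_{\rm loc},\qquad H_\delta\rightharpoonup qJ\ \text{ in }L^{8/5}_{\rm loc}.
$$
In particular $\curl A=q\rho$ and $\partial_t(q\rho)+\dive(qJ)=0$. Each product on the right of \eqref{mom} has one weakly and one strongly convergent factor. Hence
$$
\omega_\delta J_\delta^\perp-\rho_\delta H_\delta^\perp\rightharpoonup q\rho J^\perp-\rho qJ^\perp=0 .
$$
The left-hand side of \eqref{mom} converges by \eqref{conv}.

We conclude with the polar factorization of \cite{AM1}. Let $\phi=\psi/|\psi|$ where $\psi\ne0$, and $\phi=0$ elsewhere, and put $\Lambda=\im(\bar\phi D\psi)$. Since $\nabla\psi=0$ almost everywhere on $\{\psi=0\}$, we have $D\psi=\phi(\nabla\sqrt\rho+i\Lambda)$ almost everywhere. Consequently
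$$
J=\sqrt\rho\,\Lambda,\qquad\re(D\psi\otimes\overline{D\psi})=\nabla\sqrt\rho\otimes\nabla\sqrt\rho+\Lambda\otimes\Lambda,\qquad\curl J=2\nabla\sqrt\rho\wedge\Lambda+\rho\curl A .
$$
This proves \eqref{weak} and \eqref{pv}, and identifies the energy of $(\psi,A)$ with that of $(\sqrt\rho,\Lambda)$.

It remains to check the continuity in time. Let $t_n\to t$. Then $D\psi(t_n)\to D\psi(t)$ in $L^2$, and $\phi(t_n)\to\phi(t)$ locally in measure on $\{\psi(t)\neq0\}$. Outside this set $D\psi(t)=0$ almost everywhere. Hence $\nabla\sqrt\rho+i\Lambda=\bar\phi D\psi$ is continuous with values in $L^2$. The same is true of $\sqrt\rho-1$, since it is continuous in $L^2_{\rm loc}$ and $|\sqrt\rho-1|\le|\rho-1|$. Theorem \ref{thm2} is proved. \qed

\end{document}
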